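# Concentration on curves without a gap condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Without symmetry, layer solutions of $\varepsilon^2\Delta u-Vu+u^p=0$ along curves have been constructed only for $\varepsilon$ avoiding a sequence of resonant intervals. We construct them for *every* small $\varepsilon$, in every dimension, on closed geodesics, free-boundary geodesics and geodesics of the boundary. For variable $V$ we assume a generic twist condition. For constant $V$ no such condition is needed, and the geodesic may be degenerate. We also prove the Ambrosetti–Malchiodi–Ni conjecture for curves meeting the boundary, in every dimension. The results cover all Sobolev-subcritical exponents and all but a discrete set of the remaining admissible ones.

## 1. Introduction

Let $\Omega$ be a smooth bounded domain in $\mathbb R^d$, $d\ge2$, or $\mathbb R^d$ itself. Let $V$ be smooth on $\overline\Omega$ with $\inf V>0$. We study
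$$\varepsilon^2\Delta u-Vu+u^p=0,\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega. \tag{1}$$
Throughout, $n=d-1$ and $1<p<p_*$, where $p_*=\frac{d+1}{d-3}$ ($p_*=\infty$ if $d\le3$). Let $w$ be the positive radial decaying solution of $\Delta w-w+w^p=0$ in $\mathbb R^n$, and put $\sigma=\frac{p+1}{p-1}-\frac n2>0$.

A *geodesic* is an embedded critical curve $\Gamma$ of $\int_\Gamma V^\sigma$ in one of three classes:

- **I.** closed curves in $\Omega$;
- **II.** arcs in $\Omega$ with free endpoints on $\partial\Omega$, so that $\Gamma\perp\partial\Omega$;
- **III.** closed curves in $\partial\Omega$.

It is *nondegenerate* if it has no nonzero normal Jacobi field in its class. For $d=2$, every component of $\partial\Omega$ is a nondegenerate geodesic of type III.

Solutions $u_\varepsilon$ *concentrate on* $\Gamma$ if there are curves $\Gamma_\varepsilon$ of the same type, converging to $\Gamma$ in $C^1$, such that, with $d_\varepsilon=\operatorname{dist}(\cdot,\Gamma_\varepsilon)$,
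$$\sup_\Omega\Big|u_\varepsilon-V^{\frac1{p-1}}w\big(\sqrt V\,d_\varepsilon/\varepsilon\big)\Big|\to0,\qquad u_\varepsilon\le Ce^{-d_\varepsilon/(C\varepsilon)}. \tag{2}$$

### Previous results

Ni [15] conjectured that for $V\equiv1$ there are solutions with concentration sets of each dimension $1,\dots,d-1$. Ambrosetti, Malchiodi and Ni [1] conjectured concentration, at least along a sequence $\varepsilon_j\to0$, on nondegenerate weighted minimal submanifolds that are closed or meet $\partial\Omega$ orthogonally. Without symmetry, the following is known.

- **Type I.** del Pino, Kowalczyk and Wei [5] treated $d=2$ under a *gap condition* $|\varepsilon^2j^2-\lambda_*|\ge c\varepsilon$ for all $j\in\mathbb N$. After [10, 16], Mahmoudi, Sánchez and Yao [11] treated closed submanifolds of any dimension, for nonresonant $\varepsilon$.
- **Type II.** Wei and Yang [17] ($V\equiv1$) and Wei, Xu and Yang [18] treated $d=2$ under the gap condition. Guo and Yang [7] consider surfaces in $\mathbb R^3$ with $V\equiv1$, along a sequence.
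- **Type III.** For $V\equiv1$, Malchiodi and Montenegro [13], Malchiodi [12], and Mahmoudi and Malchiodi [9] obtained solutions along a sequence.

All these results assume nondegeneracy and exclude resonant $\varepsilon$. Both restrictions persist in recent work such as [6].

### New results

Dancer [4] found solutions of $\Delta u-u+u^p=0$ on $\mathbb R\times\mathbb R^n$ that bifurcate from $w$ and are periodic in the first variable $t$. Parametrize them by $I=\int u_t^2$, integrated over one period, and let $T(I)$ be the period. It is analytic near $I=0$ (§2). Let $\mathcal E_d$ be the set of $p$ for which $T$ is constant. For small $\mu\ge0$ put
$$\kappa(I)=\Big(\frac12-\frac1{p+1}\Big)\int w^{p+1}-\int_0^I\frac{dI'}{T(I')},\qquad \rho=V^{\sigma-\frac12},\qquad \ell_\mu(\gamma)=\int_\gamma V^\sigma\,\kappa(\mu/\rho).$$
A nondegenerate geodesic $\Gamma$ continues to critical curves $\Gamma_\mu$ of $\ell_\mu$. The *twist condition* is
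$$\mu\mapsto\ell_\mu(\Gamma_\mu)\ \text{ is not affine on any interval }[0,\delta]. \tag{T}$$

Call $\Gamma$ *essential* if it is an isolated critical point, with a nonzero critical group, of the finite-dimensional reduction of the length (§3). This includes all nondegenerate geodesics, and all isolated ones that are local minimizers or have nonzero local degree.

**Theorem 1.** *Let $p\notin\mathcal E_d$ and let $\Gamma$ be a geodesic of type I, II or III. Assume that either*

*(a) $V$ is constant and $\Gamma$ is essential, or*

*(b) $\Gamma$ is nondegenerate and satisfies (T).*

*Then for **every** sufficiently small $\varepsilon$, problem (1) has a solution $u_\varepsilon$, and these solutions concentrate on $\Gamma$.*

**Theorem 2** (the Ambrosetti–Malchiodi–Ni conjecture for arcs). *Let $d\ge2$ and $p\notin\mathcal E_d$. For every $V$ and every nondegenerate geodesic $\Gamma$ of type II, there are solutions concentrating on $\Gamma$ along a sequence $\varepsilon_j\to0$.*

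**Proposition 3.**

*(i) $\mathcal E_2=\emptyset$. For $d\ge3$, the set $\mathcal E_d$ lies in $[\frac{d+2}{d-2},p_*)$ and has no accumulation point there.*

*(ii) Let $p\notin\mathcal E_d$. A nondegenerate geodesic satisfies (T) if it is also critical for $\int V^{1/2}$.*

*(iii) Let $p\notin\mathcal E_d$, let $\Gamma$ be any geodesic, and let $\varpi\in C_c^\infty(\overline\Omega)$ be comparable to $\operatorname{dist}(\cdot,\Gamma)^2$ near $\Gamma$. For all $t$ outside a discrete subset of $\mathbb R$, $\Gamma$ is nondegenerate and satisfies (T) for the potential $Ve^{t\varpi}$.*

In particular, Ni's conjecture holds in the plane with no exceptional values of $\varepsilon$.

**Corollary 4.** *For every smooth bounded $\Omega\subset\mathbb R^2$, every $V$, every $p>1$ and every component $\Gamma$ of $\partial\Omega$, problem (1) has solutions concentrating on $\Gamma$ for all small $\varepsilon$.*

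We do not treat concentration sets of dimension at least two, and we do not know whether $\mathcal E_d$ is ever nonempty. We prove no rate in (2).

**Method.** The resonance comes from linearizing at $w$. We use instead a slowly modulated Dancer solution with $N\approx\lambda/\varepsilon$ periods and small *fixed* amplitude. Its only soft modes are translations, and they obey the equation of an elastic string, which has no resonance. The amplitude is sent to zero only at the end.

The string energy is an averaged Lagrangian in the sense of Whitham [19]. Condition (T) plays the role of twist in the Poincaré–Birkhoff theorem. A modified length similar to $\ell_\mu$ appears for complex solutions in [10].

## 2. The periodic profiles

We use these standard facts [8, 14]. The ground state $w$ is unique. The operator $-\Delta+1-pw^{p-1}$ on $L^2(\mathbb R^n)$ has exactly one negative eigenvalue, which we write as $-4\pi^2/T_0^2$. It is simple, with a positive radial eigenfunction $Z$. The kernel is spanned by the $\partial_iw$, and the rest of the spectrum is positive and bounded away from $0$.

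On $\mathcal C=(\mathbb R/\mathbb Z)\times\mathbb R^n$, with coordinates $(\tau,x)$, consider
$$T^{-2}D_{\tau\tau}+\Delta_xD-D+D^p=0 \tag{3}$$
for functions even in $\tau$ and radial in $x$. Let $G(x)>0$ be smooth, radial, and equal to the fundamental solution of $1-\Delta_x$ for $|x|\ge1$. For small $\eta>0$ set
$$\mathfrak Y=e^{-(1+\eta)\langle x\rangle}C^{0,1/2},\qquad \mathfrak B=\mathbb RG\oplus e^{-(1+\eta)\langle x\rangle}C^{2,1/2}.$$

The operator $1-T^{-2}\partial_\tau^2-\Delta_x$ is an isomorphism $\mathfrak B\to\mathfrak Y$. On $\tau$-averages this is radial variation of constants. On functions of zero average, the Green function decays at rate $(1+4\pi^2/T^2)^{1/2}>1+\eta$. For $p>1+\eta$, the map $(D,p)\mapsto G^p(D/G)^p\in\mathfrak Y$ is analytic on the cone $\mathfrak B_+=\{\inf D/G>0\}$, and its $D$-derivative is compact.

The analytic form of the Crandall–Rabinowitz theorem [3] now shows that the solutions near $(T_0,w)$, other than $w$, form a curve
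$$D_a=w+aZ\cos2\pi\tau+O(a^2).$$
We normalize $a$ by $2\int_0^1D_a(\tau,0)\cos2\pi\tau\,d\tau=aZ(0)$. Both $D_a$ and its period are analytic in $(a,p)$. Shifting $\tau$ by $\frac12$ changes $a$ to $-a$. We have $D_a\asymp G$, and by local elliptic estimates all derivatives of $D_a$ in $(\tau,x,a)$ are $O(D_a)$.

Define
$$S=T\int_{\mathcal C}\Big(\frac{T^{-2}D_\tau^2+|\nabla_xD|^2+D^2}2-\frac{D^{p+1}}{p+1}\Big),\qquad I=T^{-1}\int_{\mathcal C}D_\tau^2 .$$
The functions $S,I,T$ are even in $a$, and $I/a^2$ has a positive limit. So $S$ and $T$ are analytic in $I$. Since $D$ is a critical point of the action, $dS=T^{-1}(S-I)\,dT$. Hence $d\big((S-I)/T\big)=-dI/T$, and therefore
$$S=T\kappa+I,\qquad dS=\kappa\,dT .$$

If $p\notin\mathcal E_d$, then $T'(I)\ne0$ for small $I>0$. We may then use $T$ as the parameter, on an open interval $\mathbb T$ with endpoint $T_0$, and write $D^T$, $S(T)$, $I(T)$. On $\mathbb T$,
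$$S'=\kappa>0,\qquad S''\ne0,\qquad S-TS'=I. \tag{4}$$

### Proof of Proposition 3(i)

The Taylor coefficients of the period in $a$ are analytic in $p\in(1,p_*)$. So it suffices to exclude $T\equiv T_0$ when $(d-2)p<d+2$. Suppose that $T\equiv T_0$, and fix this period in (3).

Near any solution in $\mathfrak B_+$, Lyapunov–Schmidt reduction identifies the complex solutions with a finite-dimensional complex analytic set. Take the union of its one-dimensional irreducible components, and let $\mathcal A\subset\mathfrak B_+$ be the closed set of real points obtained in this way.

By Puiseux parametrization, a local branch invariant under conjugation contributes two real half-branches, and any other branch contributes none. So $\mathcal A$ is a locally finite graph with even degree at every point. Near $w$ it is the curve $\{D_a\}$.

Let $\mathcal M$ consist of those $D\in\mathcal A$ with $D_\tau<0$ on $\Sigma=(0,\frac12)\times\mathbb R^n$. For any solution, $D_\tau$ lies in the Dirichlet kernel of the linearized operator on $\Sigma$. At $D\in\mathcal M$ and at $D=w$, zero is the lowest Dirichlet eigenvalue. The second min-max value is then positive, and it stays positive nearby. Hence, for nearby solutions, a nonzero $D_\tau$ is a first eigenfunction and has a strict sign.

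It follows that $\mathcal M$ is open in $\mathcal A$ and equals $\{D_a:a>0\}$ near $w$. By the strong maximum principle and the uniqueness of $w$, the set $\mathcal M\cup\{w\}$ is closed. Its component $\mathcal K$ containing $w$ is thus a graph in which $w$ has degree one and every other point has even degree.

The linearized operator $L$ satisfies $LD=-(p-1)D^p$. Along an edge of $\mathcal K$ we have $L\dot D=0$, so $\int D^p\dot D=0$. Thus $\int D^{p+1}$ is constant on $\mathcal K$, and $\mathcal K$ is bounded in $H^1(\mathcal C)$. As $p$ is subcritical, $\mathcal K$ is bounded in $C^1$.

By moving planes, positive decaying solutions of (3) decrease in $|x|$. So the elements of $\mathcal K$ tend to zero uniformly as $|x|\to\infty$. Comparison gives $D+|\nabla D|\le C_\delta e^{-(1-\delta)|x|}$ for each $\delta>0$. Hence $\{D^p\}$ is precompact in $\mathfrak Y$, and $\mathcal K$ is precompact in $\mathfrak B$. Its limit points are nonzero nonnegative solutions, and so lie in $\mathfrak B_+$.

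Thus $\mathcal K$ is a finite graph with exactly one vertex of odd degree, which is impossible. ∎

From now on $p\notin\mathcal E_d$.

**Lemma 5.** *Let $T\in\mathbb T$ be close to $T_0$, and let $L$ be the linearization of (3) at $D^T$. Suppose $Lh=0$ and $h(\tau+1,x)=e^{i\xi}h(\tau,x)$, where $\xi\in[-\pi,\pi]$ and $h\neq0$ is $H^1$ on a period cell. Then $\xi=0$, and $h$ is a linear combination of the $d$ first derivatives of $D^T$.*

*Proof.* Consider on $L^2(\mathcal C)$ the operator
$$L_a(\xi)=-T^{-2}(\partial_\tau+i\xi)^2-\Delta_x+1-pD_a^{p-1}.$$
Separating variables shows that $L_0(\xi)$ is invertible for $0<|\xi|\le\pi$. The kernel of $L_0(0)$ is spanned by the $\partial_iw$ and $Ze^{\pm2\pi i\tau}$, so it has dimension $d+1$. For small $a$ we therefore need only consider $\xi$ in a small complex disc around $0$.

Let $\Pi_0$ be the projection onto this kernel, and let $M_a(\xi)$ be the corresponding Schur complement of $L_a(\xi)$. It is holomorphic in $\xi$, and $\Pi_0$ maps $\ker L_a(\xi)$ isomorphically onto $\ker M_a(\xi)$. We have
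$$M_0(\xi)=T_0^{-2}\operatorname{diag}(\xi^2,\dots,\xi^2,\ \xi^2+4\pi\xi,\ \xi^2-4\pi\xi).$$
By Rouché's theorem, $\det M_a$ has exactly $2d$ zeros in the disc.

Rotations and variation of the period give the following solutions of $Lh=0$:
$$T\tau\,\partial_{x_i}D-T^{-1}x_i\,\partial_\tau D,\qquad \partial_TD^T-T^{-1}\tau\,\partial_\tau D .$$
So for each of the $d$ derivatives $k_j$ of $D$ there is a periodic $\tilde k_j$ with $L(\tau k_j+\tilde k_j)=0$. Equivalently, $L_a(\xi)(k_j+i\xi\tilde k_j)=O(\xi^2)$.

The vectors $v_j(\xi)=\Pi_0(k_j+i\xi\tilde k_j)$ are independent at $\xi=0$ and satisfy $M_av_j=O(\xi^2)$. Complete them to a basis by a constant vector $v$. Computing $\det M_a$ in this basis shows that it vanishes at $0$ to order at least $2d$, and to higher order if $M_a(0)v=0$. Hence there are no other zeros, and $\dim\ker M_a(0)=d$. ∎

We shrink $\mathbb T$ so that Lemma 5 holds on it.

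## 3. The string problem

### Coordinates

For type I put $\hat\Omega=\Omega$ and $\iota=\mathrm{id}$. For types II and III let $\hat\Omega$ be the double of $\overline\Omega$, with reflection $\iota$. Then $\Gamma$ becomes a closed curve in $\hat\Omega$. Lengths of type II curves are doubled, which affects nothing.

The relevant normal bundles are orientable, hence trivial. Choose tubular coordinates $(\theta,y)\in\mathbb R/\mathbb Z\times B^n_{r_0}$ with $\Gamma=\{y=0\}$ and $d\theta$ proportional to $\sqrt V$ times arclength on $\Gamma$.

- For type II, take $\partial\Omega=\{\theta=0,\frac12\}$ with $\partial_\theta$ normal to it. Then $\iota(\theta,y)=(-\theta,y)$.
- For type III, take boundary normal coordinates with $y_n$ the signed distance to $\partial\Omega$. Then $\iota$ changes the sign of $y_n$.

The metric and $V$ are Lipschitz, and smooth on each half of $\hat\Omega$.

A *string* is a map $X(s)=(\theta(s),y(s))$ such that $X-(s,0)$ lies in $H^2(\mathbb R/\mathbb Z;\mathbb R^d)$ and is small in $C^1$. We require $X(-s)=\iota X(s)$ for type II and $y_n=0$ for type III. **All vector fields along strings obey the same symmetry.** With this convention each point stays in its own half of $\hat\Omega$ as $X$ varies, so the coefficients below depend smoothly on $X$. "Piecewise smooth" means smooth on $[0,\frac12]$ and on $[\frac12,1]$.

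### Reduction of the length

Let $Y_1,\dots,Y_m$ be a basis of the Jacobi fields of $\Gamma$. For a graph $y=y(\theta)$ put $P_i=\int y\cdot Y_i\,d\theta$. For small $(\mu,\alpha')\in\mathbb R\times\mathbb R^m$, the implicit function theorem gives a unique curve $\gamma_{\mu,\alpha'}$ near $\Gamma$ that is critical for $\ell_\mu$ under the constraints $P_i=\alpha_i$. Set
$$\ell(\mu,\alpha')=\ell_\mu(\gamma_{\mu,\alpha'}).$$
The Lagrange multipliers are $\partial_{\alpha'}\ell$. The function $\ell(0,\cdot)$ is the reduction in the definition of "essential".

We regard the $P_i$ as functions of strings, and add $P_0(X)=\int(\theta(s)-s)\,ds$. Their $L^2$-gradients depend only on $(X,X')$, and
$$\nabla P_0\cdot X'=\theta',\qquad \nabla P_i\cdot X'=0\quad(i\ge1). \tag{5}$$
For type II, everything with index $0$ in $P$, $c$ and $\alpha$ is omitted below.

### The string equation

For $\lambda>0$ define
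$$\mathcal L(X,X')=\lambda^d\rho(X)\,S(T),\qquad T=\sqrt{V(X)}\,|X'|/\lambda\in\mathbb T .$$
Let $E(X,\lambda)=\mathcal L_X-(\mathcal L_{X'})'$, with $y_n$-component zero for type III. By (4), the matrix $\mathcal H=\mathcal L_{X'X'}$ is invertible. The limit problem is
$$E(X,\lambda)=c\cdot\nabla P(X),\qquad P(X)=(0,\alpha'),\qquad c=(c_0,c'). \tag{6}$$

**Lemma 6.** *For small $\mu>0$ and small $\alpha'$, problem (6) has a piecewise smooth solution in which $X$ parametrizes $\gamma_{\mu,\alpha'}$ and*
$$\rho\,I(T)\equiv\mu,\qquad \lambda=-\partial_\mu\ell,\qquad c=(0,\lambda^{d-1}\partial_{\alpha'}\ell).$$
*It depends smoothly on $(\mu,\alpha')$. The linearization of (6) in $(X,\lambda,c)$, from $H^2$ fields to $L^2$ fields, is onto. If $\partial_\mu^2\ell\ne0$, the linearization in $(X,c)$ is an isomorphism.*

*Proof.* We determine all solutions. By (4), $E\cdot X'=\lambda^d(\rho I)'$. Multiplying (6) by $X'$, integrating and using (5) gives $c_0=0$. Then $\rho I$ equals a constant $\mu$.

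For fixed $I$, the function $T\mapsto S(T)-\kappa(I)T-I$ has a double zero at $T(I)$. So along the hypersurface $\rho I=\mu$, the Lagrangian $\mathcal L$ agrees to first order with
$$\lambda^{d-1}V^\sigma\kappa(\mu/\rho)|X'|+\lambda^d\mu .$$
Thus (6) says exactly that $X$ traces $\gamma_{\mu,\alpha'}$ with speed $\sqrt V|X'|=\lambda T(\mu/\rho)$, with the stated multipliers. The condition $P_0=0$, or the symmetry for type II, fixes the origin of $s$. Since $\int ds=1$,
$$\lambda=\int_{\gamma_{\mu,\alpha'}}\frac{\sqrt V}{T(\mu/\rho)}=-\partial_\mu\ell .$$

An element of the kernel of the linearization is piecewise smooth and gives a path solving (6) up to $O(t^2)$. Repeating the argument with $O(t^2)$ errors shows that this element is a multiple of $\partial_\mu(X,\lambda,c)$.

Since $\mathcal H$ is invertible, the linearization is Fredholm, of index $1$ in $(X,\lambda,c)$ and of index $0$ in $(X,c)$. As $\partial_\mu\lambda=-\partial_\mu^2\ell$, both claims follow. ∎

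### Proof of Proposition 3(ii) and (iii)

Suppose $\Gamma$ is critical for both $\int V^\sigma$ and $\int V^{1/2}$. Then either $\sigma=\frac12$, or its curvature and the derivative of $V$ vanish in all allowed normal directions. In both cases $\Gamma_\mu=\Gamma$, and
$$\partial_\mu^2\ell=\int_\Gamma V^{1-\sigma}\kappa''(\mu/\rho).$$
This is nonzero for small $\mu>0$, because $\kappa''=T'/T^2$ has a strict sign. This proves (ii).

For the potential $Ve^{t\varpi}$, the curve $\Gamma$ is still a geodesic. The Hessian of $\ell_0$ becomes $\mathcal J_t=\mathcal J_0+t\mathcal B$, where $\mathcal B$ is a positive definite multiplication operator. So $\mathcal J_t$ is invertible off a discrete set. The first variation $b$ of $\int V^{1/2}$ at $\Gamma$ does not depend on $t$. If $b=0$, use (ii). Otherwise
$$\partial_\mu^2\ell\big|_{\mu=0}=\kappa''(0)\int_\Gamma V^{1-\sigma}-T_0^{-2}\langle\mathcal J_t^{-1}b,b\rangle$$
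is strictly increasing in $t$ on each interval of invertibility, and vanishes at most once there. ∎

## 4. From strings to solutions

Fix a small $\mu_0>0$ and put $\lambda_0=-\partial_\mu\ell(\mu_0,0)$. Constants may depend on $\mu_0$, and $o(1)$ refers to the integer $N\to\infty$. We treat two settings together.

**(A)** Here $\partial_\mu^2\ell(\mu_0,0)\ne0$, and the unknown is $\omega=(X,c)$. The parameter $\mathsf p=(\lambda,\alpha_0,\alpha')$ ranges over
$$\mathcal P=[\lambda_0-r,\lambda_0+r]\times\mathbb R/\mathbb Z\times\overline{B_r^m},$$
with $r$ small. The variable $\alpha_0$ will be the phase of the oscillation.

**(B)** Here $\Gamma$ is nondegenerate of type II, the unknown is $\omega=(X,\lambda)$, and $\mathcal P$ is a point.

In both settings Lemma 6 gives a solution $\omega^0(\mathsf p)$ of (6), with $\mu$ near $\mu_0$, whose linearization in $\omega$ is onto. It is smooth in $\mathsf p$ and independent of $\alpha_0$.

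### The ansatz

Put $\varepsilon=\lambda/N$. Fix $K_0$ exceeding by $1$ the supremum of all the profiles below. Let $f$ vanish on $(-\infty,0]$, equal $u^p$ on $[0,K_0]$, be smooth and increasing on $(0,\infty)$, and be affine for large $u$. Let $F(u)=\int_0^uf$.

Choose radial cutoffs $\chi,\chi_1\in C_c^\infty(B_{r_0}^n;[0,1])$, with $\chi=1$ near $0$ and $\chi_1=1$ near $\operatorname{supp}\chi$. A string $X$ defines a $C^1$ diffeomorphism of $\hat\Omega$,
$$\Psi_X(s,z)=(s,z)+\chi_1(z)\big(X(s)-(s,0)\big),$$
equal to the identity outside the tube.

Let $H$ be the Hilbert space of $\iota$-invariant functions with norm $\|v\|^2=N^d\int(N^{-2}|\nabla v|^2+Vv^2)$. We identify $H^*$ with the invariant functionals. Define
$$J_X(v)=N^d\int_{\hat\Omega}\Big(\frac{\varepsilon^2|\nabla u|^2+Vu^2}2-F(u)\Big),\qquad u=v\circ\Psi_X^{-1}.$$

In the tube we use the fast variables $(\tau,x)=N(s,z)$, and $\nabla$ now refers to them. There the norm of $H$ is uniformly equivalent to that of $H^1(d\tau\,dx)$.

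Differentiating $v\circ\Psi_{X+tY}^{-1}$ in $t$ gives
$$\partial_XJ_X(v)[Y]=-N\langle J_X'(v),\Xi_Y\cdot\nabla v\rangle,\qquad \Xi_Y=(D\Psi_X)^{-1}\chi_1Y, \tag{7}$$
provided $u$ is $H^2$ near the support of the variation. On $\operatorname{supp}\chi$ we have $\Xi_Y=\Theta^{-1}Y$, where $\Theta$ is the matrix with columns $X',e_1,\dots,e_n$.

On $\operatorname{supp}\chi$, the density of $J_X$ with respect to $d\tau\,dx$ has the form
$$\tfrac12A\nabla v\cdot\nabla v+B\big(\tfrac12Vv^2-F(v)\big).$$
Here $A,B,V$ are functions of $z$ and of $q(s)=(X(s),X'(s),\lambda,\alpha_0)$. Setting $z=0$ and freezing $q$ gives a constant-coefficient equation. To solve it, decompose $(0,x)=\beta(x)X'+x^\perp$ orthogonally in the metric at $X$. Then
$$Q(\tau,x;q)=V^{\frac1{p-1}}D^T\big(\tau+\alpha_0+\beta(x),\ \sqrt V|x^\perp|/\lambda\big),\qquad T=\sqrt V|X'|/\lambda,$$
is a solution. It is $1$-periodic in $\tau$, and its action per period is $\mathcal L(X,X')$.

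Let $L_q$ be the frozen linearization at $Q$. By Lemma 5, its only quasi-periodic null functions are combinations of
$$k_i=(\Theta^{-1}e_i)\cdot\nabla Q,\qquad 0\le i\le n.$$
Note that $X'\cdot k=\partial_\tau Q$. Let $\zeta^i$ be the basis of $\ker L_q$ dual to the $k_i$ in $L^2(\mathcal C)$.

Put $U=\chi(z)Q(\tau,x;q(s))$. For a function $b(\tau,x;s)$ that is $1$-periodic in $\tau$, write
$$[b]=N^{-1/2}\chi(x/N)\,b(\tau,x;\tau/N).$$
We also regard $[b]$ as a functional, by integration against $d\tau\,dx$.

**Proposition 7.** *For large $N$ there are $C^1$ maps $\mathsf p\mapsto(\omega,\psi)$ such that $\omega\to\omega^0$ in $C^1(\mathcal P)$, with $X$ measured in $H^2$, and $\psi$ is bounded in $C^1(\mathcal P;H)$. They satisfy*
$$N^{1/2}J_X'(U+N^{-1/2}\psi)+\big[(c\cdot\nabla P(X))\cdot\zeta\big]=0,\qquad P(X)=(0,\alpha'). \tag{8}$$

The proof uses an elementary averaging estimate. If $b(\tau,s)$ is $1$-periodic in $\tau$ and piecewise absolutely continuous in $s$, then freezing $s$ on intervals of length $1/N$ gives
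$$\Big|\int_0^1b(Ns,s)\,ds-\int_0^1\!\!\int_0^1b\,d\tau\,ds\Big|\le\frac CN\Big(\sup|b|+\int_0^1\sup_\tau|\partial_sb|\,ds\Big). \tag{9}$$

### Step 1. Uniform smoothness

Write
$$N^{1/2}J_X'(U+N^{-1/2}\psi)=\mathcal R_X+L_X\psi+\mathcal N,\qquad \mathcal R_X=N^{1/2}J_X'(U),\quad L_X=J_X''(U).$$
Subtract the frozen equation from $J_X'(U)$. Three kinds of terms remain:

- differences between the coefficients at $z=x/N$ and at $z=0$, which are $O(|x|/N)$;
- terms where $\partial_\tau$ falls on $q(\tau/N)$, which are linear in $N^{-1}q'$;
- cutoff terms, which are exponentially small in $N$.

Therefore
$$\langle\mathcal R_X,h\rangle=N^{-1/2}\int\big(R_N+K_NX''(s)\big)\cdot(h,\nabla h)\,d\tau\,dx. \tag{10}$$
Here $R_N,K_N$ are functions of $(\tau,x,q)$. They and their $q$-derivatives decay exponentially in $x$, uniformly in $N$. Up to $O(N^{-1}e^{-|x|/C})$, they equal functions $R,K$ that are independent of $N$, periodic in $\tau$, and Lipschitz in $(\tau,x)$ with exponentially decaying gradients.

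Since $d\tau=N\,ds$ and $H^2\subset C^1$, formula (10) shows that $\mathcal R_X\in H^*$ is uniformly bounded in $C^2$ as a function of $(X,\lambda,\alpha_0)$. The same holds for $L_X:H\to H^*$, because $f'(U)=p\chi^{p-1}Q^{p-1}$. It also holds for the multiplier term in (8).

To bound $\mathcal N$, choose $\eta>0$ with $2\eta\le\min(p-1,1)$ and $H^1\subset L^{2+2\eta}$. Then $|f^{(j+1)}(u)|\le Cu^{2\eta-j}$ for $u>0$ and $j=0,1,2$. Treating $|t|\le U/2$ and $|t|>U/2$ separately, we get
$$|f'(U+t)-f'(U)|\le C|t|^\eta,\qquad |f'(U+t)-f'(U)-f''(U)t|\le C|t|^{1+\eta}U^{\eta-1}.$$
Also $|\partial_qU|\le C\langle x\rangle U\le CU^{1-\eta}$.

Hence the density of $\mathcal N$ and its $q$-derivative are bounded by $CN^{-\eta/2}|\psi|^{1+\eta}$. Its derivative in a direction $\dot\psi$ is bounded by $CN^{-\eta/2}|\psi|^\eta|\dot\psi|$. By the Sobolev inequality, $\mathcal N\to0$ in $C^1$ on bounded sets.

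### Step 2. The solvability condition

Let $X$ be piecewise smooth. Integrating (10) by parts gives $\mathcal R_X=[r_X]+o(1)$, where $s\mapsto r_X(s)\in L^2(\mathcal C)$ is piecewise smooth. The boundary terms at $s=0,\frac12$ are $O(N^{-1/2})$. We claim that
$$\int_{\mathcal C}r_X(s)\,k=-E(X,\lambda)(s). \tag{11}$$

Apply (7) with $v=U$ and a smooth $Y$ supported away from $s=0,\frac12$. Since $\Xi_Y\cdot\nabla U=N^{1/2}[Y\cdot k]+O(N^{-1/2})$ in $H$,
$$\langle\mathcal R_X,[Y\cdot k]\rangle=-N^{-1}\partial_XJ_X(U)[Y]+o(1).$$
On the right only the coefficients of $J_X$ are differentiated. Because $Q$ is a critical point of the frozen action, differentiating only the coefficients of that action gives the full derivative of $\mathcal L$. By (9), the right side therefore tends to
$$-\int(\mathcal L_X\cdot Y+\mathcal L_{X'}\cdot Y')\,ds=-\int E\cdot Y\,ds .$$
The left side tends to $\int Y\cdot\int_{\mathcal C}r_Xk$. This proves (11). For type III, the $y_n$-component holds by parity.

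Comparing the coefficients of $X''$ in (11) gives
$$\int_{\mathcal C}(KY)\cdot(k_i,\nabla k_i)=(\mathcal HY)_i. \tag{12}$$

### Step 3. An approximate solution

Let $X$ be piecewise smooth, and let $s\mapsto b(s)\in H^2(\mathcal C)$ be continuous and piecewise smooth. Then
$$L_X[b]=[L_qb]+o(1)\quad\text{in }H^*. \tag{13}$$
Indeed, slow derivatives carry a factor $N^{-1}$, and the coefficients are bounded and converge to the frozen ones locally uniformly in $x$. If $b$ jumps at $s=0,\frac12$, we cut off $[b]$ on the adjacent period cells. This costs $O(N^{-1/2})$.

At $\omega^0$, equations (6) and (11) show that $r_X+(c\cdot\nabla P)\cdot\zeta$ is orthogonal to $\ker L_q$ for each $s$. Let $b(s)\perp\ker L_q$ solve
$$L_qb=-r_X-(c\cdot\nabla P)\cdot\zeta ,$$
and let $\psi^0$ be $[b]$, symmetrically cut off as above. It is bounded in $C^2(\mathcal P;H)$.

Let $\mathcal G_N(\mathsf p,e)$ be the residual of the two equations in (8) at $(\omega^0,\psi^0)+e$. Let $\mathcal G_N^0$ be the same map without $\mathcal N$. On a fixed ball of $e$'s we have shown:
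$$\mathcal G_N^0\text{ is bounded in }C^2,\qquad \mathcal G_N-\mathcal G_N^0\to0\text{ in }C^1,\qquad \sup_{\mathcal P}\|\mathcal G_N^0(\mathsf p,0)\|\to0. \tag{14}$$

### Step 4. Approximate null vectors are slow translations

**Lemma 8.** *At $\omega^0$, suppose $\|h_N\|\le1$ and $\|L_Xh_N\|_{H^*}\to0$. Then*
$$h_N=[W_N\cdot k]+o(1)\ \text{ in }H,$$
*for vector fields $W_N(s)$ with $\|W_N\|_{L^2}\le C$ and $\|W_N'\|_{L^2}=o(N)$.*

*Proof.* Take an even $\phi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For frozen $q$ define
$$\Pi h(\tau)=\int\phi(\tau-\tau')\,\zeta(\tau',x)\,h(\tau',x)\,d\tau'dx,\qquad \mathcal D_qh=\big(h-\Pi h\cdot k,\ (\Pi h)'\big).$$
The operator $\mathcal D_q:H^1(\mathbb R^d)\to H^1(\mathbb R^d)\times L^2(\mathbb R)$ is bounded and commutes with integer shifts in $\tau$. Since $\Pi k_i=e_i$, the same formula annihilates each $k_i$.

For every $\delta>0$ we claim, uniformly for $q$ in a compact set,
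$$\|\mathcal D_qh\|^2\le\delta\|h\|_{H^1}^2+C_\delta\|L_qh\|_{H^{-1}}^2. \tag{15}$$
By the Bloch decomposition it suffices to prove this for quasi-periodic $h$, uniformly in $\xi$. If it failed, there would be unit vectors $h_j$ with $L_{q_j}h_j\to0$ and $\|\mathcal D_{q_j}h_j\|^2>\delta$. On a period cell, $L_q$ is a coercive operator plus a compact one. So a subsequence converges strongly to a quasi-periodic null function. By Lemma 5, $\mathcal D_q$ annihilates it, a contradiction.

Now define $\Pi_N,\mathcal D_N$ by the same formulas, with $\chi\zeta$ and $\chi k$ evaluated at $q(\tau/N)$. Fix a large $\Lambda$, and let $h'=\chi(x/\Lambda)h_N$. The operator $L_X$ is coercive away from the curve, so
$$\limsup_N\big(\|h_N-h'\|^2+\|L_Xh'\|^2\big)\le C/\Lambda .$$

Split $h'=\sum_j\varphi_j(\tau)h'$, using a partition of unity at scale $\Lambda$ with bounded overlap. On each piece, $L_X$ and $\mathcal D_N$ differ from frozen operators by $o(1)$ in norm, uniformly in $j$. The commutators satisfy $\sum_j\|(L_X\varphi_j-\varphi_jL_X)h'\|^2\le C/\Lambda^2$. The functions $\mathcal D_N(\varphi_jh')$ also have bounded overlap. Applying (15) to each piece and summing gives
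$$\limsup_N\|\mathcal D_Nh_N\|^2\le C\delta+C(1+C_\delta)/\Lambda .$$
Let $\Lambda\to\infty$ and then $\delta\to0$. The lemma follows with $W_N(s)=N^{1/2}\Pi_Nh_N(Ns)$, which inherits the required symmetry from $h_N$. ∎

### Step 5. Uniform surjectivity

We claim that $\mathsf D_N=\partial_e\mathcal G_N^0(\mathsf p,0)$ has a right inverse bounded uniformly in $\mathsf p$ and in large $N$. Equivalently, its adjoint is uniformly bounded below.

Suppose not. Along a subsequence there are $h_N\in H$ and finite-dimensional vectors $\beta_N$ with
$$\|h_N\|+|\beta_N|=1,\qquad \mathsf D_N^*(h_N,\beta_N)\to0. \tag{16}$$
By (14) and compactness we may assume that $\mathsf p$ is fixed and $\beta_N\to\beta_\infty$.

Variations of $\psi$ give $L_Xh_N\to0$. By Lemma 8, $h_N=[W_N\cdot k]+o(1)$. We may assume $W_N\rightharpoonup W$ in $L^2$.

*The convergence is strong.* Choose smooth $\widetilde W_N\to W$ in $L^2$ with $\|\widetilde W_N'\|_{L^2}=o(N)$. Let $Y_N$ have mean zero, with $Y_N''$ equal to $\mathcal H^{-1}(W_N-\widetilde W_N)$ minus its mean. That mean tends to zero. Also $Y_N\rightharpoonup0$ in $H^2$, so $Y_N\to0$ in $C^1$.

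Test (16) with the variation $Y_N$ of $X$. Every term is $O(\|Y_N\|_{C^1})$ except the term $K_NY_N''$ from (10). The fields $Y_N''$ and $W_N$ are bounded in $L^2$, and their derivatives are $o(N)$ in $L^2$. So (9) and (12) give
$$o(1)=\int\mathcal HY_N''\cdot W_N\,ds=\|W_N\|_{L^2}^2-\|W\|_{L^2}^2+o(1).$$
Thus $W_N\to W$ in $L^2$.

*The limit is zero.* Put $\mathcal S(\omega)=c\cdot\nabla P-E$. Fix a piecewise smooth direction $\dot\omega$ and a smooth field $\widetilde W$. Let $g_N(t)$ be the first component of $\mathcal G_N^0(\mathsf p,(t\dot\omega,0))$, paired with $[\widetilde W\cdot k]$, where $k$ is evaluated at $\omega^0+t\dot\omega$.

By (9), (11) and (13),
$$g_N(t)\to\int\mathcal S(\omega^0+t\dot\omega)\cdot\widetilde W\,ds$$
for each small $t$. The $g_N$ are bounded in $C^2$, so their derivatives converge too. In $g_N'(0)$, the term in which the test function is differentiated is $o(1)$, by (14). Hence
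$$\big\langle(\mathsf D_N\dot\omega)_1,[\widetilde W\cdot k]\big\rangle\to\int\mathcal S'(\omega^0)\dot\omega\cdot\widetilde W\,ds .$$

We also have $\limsup\|h_N-[\widetilde W\cdot k]\|\le C\|W-\widetilde W\|_{L^2}$. Letting $\widetilde W\to W$, we deduce from (16) that
$$\int\mathcal S'(\omega^0)\dot\omega\cdot W\,ds+\beta_\infty\cdot P'(X)\dot X=0 .$$
This holds for a dense set of $\dot\omega$. Since the linearization of (6) is onto, $W=0$ and $\beta_\infty=0$. Then $\|h_N\|+|\beta_N|\to0$, contradicting (16).

### Step 6. The nonlinear equation

By Step 5 and (14), the right inverse $\mathsf R_N=\mathsf D_N^*(\mathsf D_N\mathsf D_N^*)^{-1}$ is bounded in $C^1(\mathcal P)$. For large $N$, the map
$$g\mapsto g-\mathcal G_N(\mathsf p,\mathsf R_Ng)$$
is a contraction of a fixed small ball. Its fixed point $g(\mathsf p)$ is $C^1$ and tends to zero uniformly.

Interpolation in (14) gives $\partial_{\mathsf p}\mathcal G_N(\mathsf p,0)\to0$ uniformly. Differentiating $\mathcal G_N(\mathsf p,\mathsf R_Ng)=0$ then gives $\partial_{\mathsf p}g\to0$. So $e=\mathsf R_Ng\to0$ in $C^1(\mathcal P)$, which proves Proposition 7. ∎

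## 5. Proofs of Theorems 1 and 2

Let $v=U+N^{-1/2}\psi$ and $u=v\circ\Psi_X^{-1}$ be given by Proposition 7.

### Removing the multipliers

For a nondegenerate geodesic of type II there are no multipliers. Otherwise we are in setting (A). Fix $\lambda$ and define
$$\Phi(\alpha_0,\alpha')=N^{-1}J_X(v).$$

By (8), $J_X'(v)$ is the function $-N^{-1}\chi\,(c\cdot\nabla P)\cdot\zeta$, whose $L^2$ norm is $O(|c|N^{-1/2})$. Thus $u$ solves an elliptic equation with Lipschitz coefficients and $L^2$ right side. So $u\in H^2_{\rm loc}$ in the tube, and (7) applies. With a dot denoting a derivative in $(\alpha_0,\alpha')$,
$$\dot\Phi=-\big\langle J_X'(v),\ \Xi_{\dot X}\cdot\nabla v-N^{-1}\dot v\big\rangle .$$

Since $\partial_{\alpha_0}Q=X'\cdot k$, we have in $L^2(\operatorname{supp}\chi)$
$$\Xi_{\dot X}\cdot\nabla v-N^{-1}\dot v=\chi\,(\dot X-N^{-1}\dot\alpha_0X')\cdot k+O\big(N^{-1/2}\|\dot X\|_{H^2}+N^{-3/2}\|\dot\psi\|\big).$$
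Now use (9), (5), and the exact relation $P'(X)\dot X=(0,\dot\alpha')$. For unit directions this gives
$$\dot\Phi=c'\cdot\dot\alpha'-N^{-1}c_0\dot\alpha_0+|c|\,O\big(N^{-1}\|\dot X\|_{H^2}+N^{-2}\big).$$

Because $\omega^0$ is independent of $\alpha_0$, Proposition 7 gives $\|\partial_{\alpha_0}X\|_{H^2}\to0$. Consequently
$$\partial_{\alpha'}\Phi=c'+o(|c|),\qquad N\partial_{\alpha_0}\Phi=-c_0+o(|c|). \tag{17}$$
So for large $N$ we have $c=0$ at every critical point of $\Phi$.

If $\Gamma$ is nondegenerate, $\Phi$ is a $C^1$ function on a circle and has a critical point.

Suppose instead that $V$ is constant and $\Gamma$ is essential. Then
$$\ell(\mu,\alpha')=\frac{\kappa(\mu/\rho)}{\kappa(0)}\,\ell(0,\alpha').$$
Take $r$ so small that $0$ is the only critical point of $\ell(0,\cdot)$ in $\overline{B_r^m}$. Let $N\to\infty$ and $\lambda\to\lambda_0$. By (17) and Lemma 6, $\nabla\Phi$ converges uniformly to a positive smooth multiple of $(0,\nabla\ell(0,\alpha'))$.

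For the negative of this limiting field, $\mathbb R/\mathbb Z\times\overline{B_r^m}$ is an isolating neighborhood. Its homology Conley index is $H_*(S^1)$ tensored with the critical groups of $\ell(0,\cdot)$, so it is nonzero. For type II the circle factor is absent.

The Conley index is unchanged by uniformly small perturbations of the vector field, and a gradient flow with nonzero index has a critical point in the neighborhood [2]. If $\Phi$ had no critical point, neither would a sufficiently close smooth approximation of it. Hence $\Phi$ has a critical point.

### The shape of the solution

When $c=0$, the restriction of $u$ to $\Omega$ is a weak Neumann solution of $-\varepsilon^2\Delta u+Vu=f(u)$. It is nonzero and $f\ge0$, so $u>0$.

In the variables rescaled by $\varepsilon^{-1}$, the difference $u-U\circ\Psi_X^{-1}$ has $H^1$ norm $O(N^{-1/2})$. As $f$ grows linearly, local elliptic estimates bound $u$ by its local $L^2$ norms, and bound $\nabla u$ near the tube. The functions $U\circ\Psi_X^{-1}$ are equicontinuous in these variables. Therefore
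$$\sup|u-U\circ\Psi_X^{-1}|\to0 .$$
In particular $u<K_0$, and $u$ solves (1).

Let $\Gamma_\varepsilon$ be the curve traced by $X$ in $\overline\Omega$. Its $C^1$ distance from $\Gamma$ is $O(\mu_0+r)+o(1)$. At the point $X(s)+(0,x/N)$ we have $d_\varepsilon/\varepsilon=|x^\perp|/\lambda+o(1)$, locally uniformly in $x$. Also $D^T-w=O(\sqrt{\mu_0})$, and both profiles decay exponentially. So the supremum in (2) is at most $C\sqrt{\mu_0}+o(1)$, with $C$ independent of $\mu_0$.

It follows that $u^{p-1}\le V/2$ wherever $d_\varepsilon\ge C\varepsilon$. The usual Caccioppoli iteration on balls in that region gives the exponential bound in (2), with constants independent of $\mu_0$.

### Conclusion

Under hypothesis (b) of Theorem 1, condition (T) provides arbitrarily small $\mu_0>0$ with $\partial_\mu^2\ell(\mu_0,0)\ne0$. Under hypothesis (a), every small $\mu_0>0$ has this property, because $\kappa''\neq0$.

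Given $\delta>0$, fix such a $\mu_0$, and then $r$, sufficiently small. For **any** small $\varepsilon$ put
$$N=\lfloor\lambda_0/\varepsilon\rfloor,\qquad\lambda=N\varepsilon .$$
Then $\lambda\to\lambda_0$ as $\varepsilon\to0$, so setting (A) applies. For every $\varepsilon<\varepsilon(\delta)$ we obtain a solution for which both the supremum in (2) and the $C^1$ distance from $\Gamma_\varepsilon$ to $\Gamma$ are below $\delta$. Letting $\delta$ tend to zero slowly enough with $\varepsilon$ proves Theorem 1.

For Theorem 2, use setting (B), which needs no twist condition. For each small $\mu_0>0$ and all large $N$ it gives a solution with $\varepsilon=\lambda_N/N$, where $\lambda_N\to\lambda_0$. Take a sequence $\mu_0\to0$, and for each term choose $N$ large enough. ∎

Corollary 4 follows from Theorem 1(b) and Proposition 3(i)–(ii), since a boundary component of a planar domain has no normal variations within $\partial\Omega$.
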